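\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}
\newtheorem*{conj}{Conjecture}
\numberwithin{equation}{section}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\WF}{WF}
\newcommand{\RR}{\mathbb R}
\newcommand{\NN}{\mathcal N}
\newcommand{\EE}{\mathcal E}
\newcommand{\OO}{\mathcal O}

\title[Critical points and the fractal uncertainty principle]
{Critical points of eigenfunctions\\ and the fractal uncertainty principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that on a closed surface with Anosov geodesic flow, every Laplace eigenfunction of large frequency $\lambda$ has at least $c\lambda$ local extrema in any given open set. For an arbitrary metric on a closed surface of negative Euler characteristic, we prove that the number of local extrema tends to infinity with $\lambda$. This answers a question of Yau for these surfaces. The extrema come from pairs of waves which cross transversally. In the Anosov case the fractal uncertainty principle supplies such a pair at every point, and we compare its additive energy with the curvature of the level sets.
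\end{abstract}

\maketitle

\addtocounter{section}{1}

This paper is about the critical points of Laplace eigenfunctions. Let $(M,g)$ be a closed connected $C^\infty$ Riemannian surface and let $u$ be a real-valued solution of
\begin{equation}\label{e:eig}
-\Delta u=\lambda^2u,\qquad \|u\|_{L^2(M)}=1.
\end{equation}
Yau~\cite[Problem~76]{Yau} asked whether the number of critical points of $u$ has to grow with $\lambda$. Jakobson--Nadirashvili~\cite{JN} showed that in general it does not: some metric on the two-torus has a sequence of eigenfunctions with a bounded number of critical points. Their metric has integrable geodesic flow, and the question remained open for chaotic flows, even on hyperbolic surfaces.

For an open set $\Omega\subset M$, put
$$
\NN(u;\Omega):=\sup_{s>0}\ \#\big\{\text{connected components of $\{|u|>s\}$ with closure in $\Omega$}\big\}.
$$
Each of these components contains a local extremum of $u$. Thus $\NN(u;\Omega)$ is a lower bound for the number of critical points in $\Omega$, and a curve of critical points is counted at most once. Our first result is a linear lower bound.

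\begin{theo}\label{t:main}
Assume that the geodesic flow of $M$ is Anosov, for instance that $M$ has negative curvature. Then for each nonempty open set $\Omega\subset M$ there exist $c,\lambda_0>0$ such that every real-valued solution of~\eqref{e:eig} with $\lambda\geq\lambda_0$ satisfies
$$
\NN(u;\Omega)\geq c\lambda.
$$
\end{theo}

If we ask for neither a rate nor a location, then the hypothesis on the flow can be replaced by a topological one.

\begin{theo}\label{t:genus}
Assume that $\chi(M)<0$, and let $g$ be any metric on $M$. Then $\NN(u_j;M)\to\infty$ for every sequence of real-valued solutions of~\eqref{e:eig} with $\lambda_j\to\infty$.
\end{theo}

By~\cite{JN}, Theorem~\ref{t:genus} is false for $\chi(M)=0$. We do not settle the case $\chi(M)>0$.

The earlier lower bounds in negative curvature that we know of count nodal domains, or zeros on the fixed curve of a reflection. Ghosh--Reznikov--Sarnak~\cite{GRS} obtained a power of $\lambda$ for Hecke--Maass forms on the modular surface, assuming the Lindel\"of hypothesis. Jang--Jung~\cite{JJ} proved unconditionally that the number of nodal domains tends to infinity for Hecke--Maass forms on arithmetic triangles. For negatively curved surfaces with a reflection symmetry, Jung--Zelditch~\cite{JZ} proved growth along a subsequence of density one, and Zelditch~\cite{Zelditch} gave a logarithmic rate. In the other direction, Polterovich--Sodin~\cite{PS} bounded the number of nodal domains on which $|u|$ exceeds a fixed level, and Buhovsky--Logunov--Sodin~\cite{BLS} found eigenfunctions with infinitely many isolated critical points.

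Theorem~\ref{t:main} differs from these lower bounds in three ways:
\begin{itemize}
\item It applies to every eigenfunction, with no exceptional subsequence.
\item It uses neither a symmetry nor an arithmetic structure.
\item It finds the critical points in an arbitrary open set.
\end{itemize}
It gives no information on nodal domains, since the level $s$ is positive. Nor do we expect the order $\lambda$ to be optimal. Random waves have on the order of $\lambda^2$ nodal domains~\cite{NS}, which suggests the following statement. We do not prove it.

\begin{conj}
Under the assumptions of Theorem~\ref{t:main}, $\NN(u;\Omega)\geq c\lambda^2$ for large $\lambda$.
\end{conj}

The proof of Theorem~\ref{t:main} has two parts, outlined next. From now on $h:=\lambda^{-1}$.

\subsection{Crossing waves via the fractal uncertainty principle}

A sequence $u_j$ of solutions of~\eqref{e:eig} with $h_j\to0$ has \emph{semiclassical measure} $\mu$ if
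$$
\langle \Op_{h_j}(a)u_j,u_j\rangle\to\int a\,d\mu\quad\text{for all }a\in C_0^\infty(T^*M).
$$
Every sequence has a subsequence with this property, and $\mu$ is a probability measure on $S^*M$ invariant under the geodesic flow~\cite[Chapter~5]{Zworski}.

\begin{defi}
We call $x_0\in M$ a \textbf{crossing point} of $\mu$ if $\supp\mu\cap S^*_{x_0}M$ contains two linearly independent covectors.
\end{defi}

We reduce the counting problem to the existence of crossing points:

\begin{theo}\label{t:reduction}
Assume that $M$ has no conjugate points. Let $u_j$ be real-valued solutions of~\eqref{e:eig} with semiclassical measure $\mu$, and let $\Omega$ be an open set containing a crossing point of $\mu$. Then
$$
\liminf_{j\to\infty}\ h_j\,\NN(u_j;\Omega)>0.
$$
\end{theo}

Crossing points are provided by the fractal uncertainty principle of Dyatlov--Zahl~\cite{DZ}. Suppose that a wave avoids an open subset of $S^*M$. Propagating in both directions for logarithmically long times confines it to a fractal family of stable leaves, and also to a fractal family of unstable leaves. The principle says that no function satisfies both constraints. Bourgain--Dyatlov~\cite{BD} proved it for all regular subsets of the line of dimension less than one. The following consequence is due to Dyatlov--Jin~\cite{DJ} in constant curvature and to Dyatlov--Jin--Nonnenmacher~\cite{DJN} in general; see~\cite{Nonnenmacher} for a survey.

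\begin{prop}[\cite{DJN}]\label{p:fup}
On a closed connected surface with Anosov geodesic flow, every semiclassical measure has support equal to $S^*M$.
\end{prop}

The uncertainty principle enters our argument through this statement. An entropy bound could not replace it, since an invariant measure of large entropy may avoid $\Omega$.

Theorem~\ref{t:main} follows from Theorem~\ref{t:reduction}. Indeed, if it failed, there would be a sequence with $h_j\to0$ and $h_j\NN(u_j;\Omega)\to0$, which we may assume to have a semiclassical measure $\mu$. By Proposition~\ref{p:fup}, every point of $M$ is a crossing point of $\mu$. An Anosov surface has no conjugate points~\cite{Klingenberg}, so Theorem~\ref{t:reduction} gives a contradiction.

\subsection{Critical points via additive energy}

Consider the energy density
\begin{equation}\label{e:P}
P:=u^2+h^2|\nabla u|^2.
\end{equation}
It is constant for a plane wave and oscillates where two waves cross. In dimension two, $P$ solves an elliptic equation away from the critical points of $u$; this goes back to Payne--Philippin~\cite{PP}. Combining that equation with the Gauss--Bonnet formula for the sets $\{|u|>s\}$, we show that on a suitable disc $D\subset\Omega$,
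\begin{equation}\label{e:outline1}
\int_{D\cap\{P\leq A\}}|h\nabla P|^2\ \lesssim\ h^2A^2\big(\NN(u;\Omega)+1\big)+hA.
\end{equation}

Near a crossing point we extract from $u$ two waves $f_1,f_2$ travelling in transversal directions, and prove that
\begin{equation}\label{e:outline2}
\int|f_1f_2|^2\ \gtrsim\ 1.
\end{equation}
This integral is an additive energy: on a flat torus it is a weighted count of the quadruples of frequencies with $\xi_1+\xi_2=\xi_1'+\xi_2'$. In~\cite{DZ}, an upper bound on additive energy leads to an uncertainty principle. Here the uncertainty principle leads to a lower bound on additive energy.

A chord of a circle determines its endpoints, and for this reason $f_1f_2$ can be recovered from $h\nabla P$ by a pseudodifferential operator. The remaining difficulty is that~\eqref{e:outline1} is weak for large $A$, and $P$ is only known to be bounded by roughly $h^{-1}$. We show that the region $\{P>Lh^{-1/2}\}$ contributes little to~\eqref{e:outline2} when $L$ is a large constant. Taking $A=Lh^{-1/2}$ then gives $1\lesssim h\,\NN(u;\Omega)$.

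\subsection{Structure of the paper}
\begin{itemize}
\item In~\S\ref{s:prelim}, we collect standard estimates on eigenfunctions and spectral multipliers.
\item In~\S\ref{s:level}, we prove a precise form of~\eqref{e:outline1}.
\item In~\S\ref{s:energy}, we estimate the additive energy and prove Theorem~\ref{t:reduction}.
\item In~\S\ref{s:genus}, we prove Theorem~\ref{t:genus}.
\end{itemize}

\section{Semiclassical preliminaries}\label{s:prelim}

This section contains known estimates, in the form in which we use them.

\subsection{Pseudodifferential operators and eigenfunction bounds}

We use the calculus of~\cite{Zworski}. We write $\Psi_h^{\mathrm{comp}}$ for the class of compactly microlocalized pseudodifferential operators and $\WF_h$ for the wavefront set. In coordinates, $\Op_h$ is the standard quantization and $D_k=-i\partial_{x_k}$. If $a$ lies in a bounded subset of $C_0^\infty(T^*\RR^2)$, then for each $N$ the kernel of $\Op_h(a)$ satisfies
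\begin{equation}\label{e:kernel}
|\Op_h(a)(x,y)|\leq C_Nh^{-2}\langle (x-y)/h\rangle^{-N},\qquad\langle z\rangle:=(1+|z|^2)^{1/2}.
\end{equation}
We put $k_h(z):=h^{-2}\langle z/h\rangle^{-4}$, so that $\int k_h$ does not depend on $h$.

Solutions of~\eqref{e:eig} are microlocalized on $S^*M$. For all $x\in M$ and $r>0$ they satisfy
\begin{equation}\label{e:sogge}
\|u\|_{L^\infty}\leq Ch^{-1/2},\qquad \|u\|_{L^6}\leq Ch^{-1/6},\qquad \int_{B(x,r)}u^2\leq Cr.
\end{equation}
The first two bounds are in~\cite[\S5.1]{SoggeBook}. The third is in~\cite{SoggeBalls} for $r\geq h$, and follows from the first for $r<h$. Elliptic regularity gives
\begin{equation}\label{e:elliptic}
P(x)\leq Ch^{-2}\int_{B(x,h)}u^2,\qquad \int_M\big(P+h^4|\nabla^2u|^2\big)\leq C.
\end{equation}

\subsection{Spectral multipliers}

For a Schwartz function $m$, write $m_\lambda:=m(\lambda-\sqrt{-\Delta})$. Let $10r_0$ be the injectivity radius of $M$. Fix a Schwartz function $\sigma$ with $\sigma(0)=1$ and $\supp\hat\sigma\subset(r_0,2r_0)$, and put $\Pi:=\sigma_\lambda$. Then $\Pi u=u$. By~\cite[Lemma~5.1.3]{SoggeBook}, see also~\cite[\S2]{BS}, the kernel of $\Pi$ is
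\begin{equation}\label{e:parametrix}
\Pi(x,y)=h^{-1/2}e^{id(x,y)/h}a(x,y;h)+\OO(h^\infty),
\end{equation}
where $a$ is bounded in $C^\infty$ and supported in $\{r_0\leq d(x,y)\leq2r_0\}$.

For longer times we use the following bound; see~\cite{Berard} and~\cite[\S3.6]{Hangzhou}.

\begin{lemm}\label{l:dispersive}
Assume that $M$ has no conjugate points and $\hat m\in C_0^\infty(\RR\setminus\{0\})$. Then the kernel of $m_\lambda$ is bounded by $C_mh^{-1/2}$.
\end{lemm}

To recall the reason, the Hadamard parametrix on the universal cover writes this kernel, modulo $\OO(h^\infty)$, as a finite sum over deck transformations $\gamma$. Each term has the form $h^{-1/2}e^{\pm id(x,\gamma y)/h}$ times a bounded amplitude.

\subsection{A bilinear estimate}

The next lemma is a version of H\"ormander's bilinear estimate~\cite{Hormander}; compare~\cite[Proposition~3.1]{BS}. Fix coordinates centered at $x_0\in M$. Functions compactly supported in the chart are extended by zero to $\RR^2$.

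\begin{lemm}\label{l:bilinear}
Let $V,V'\subset\RR^2\setminus\{0\}$ be closed cones with $V\cap(\pm V')=\emptyset$. There exists $\delta_0>0$ with the following property. Let $G,G'\in\Psi_h^{\mathrm{comp}}$ have kernels compactly supported in $\{|x|,|y|<\delta_0\}$, and assume that $\WF_h(G)\subset\{\xi\in V\}$ and $\WF_h(G')\subset\{\xi\in V'\}$. Then for all $z\in\RR^2$ and $f,f'\in L^2(M)$,
$$
\int|G\Pi f(x)|^2\,|G'\Pi f'(x+z)|^2\,dx\leq C\|f\|_{L^2}^2\|f'\|_{L^2}^2.
$$
\end{lemm}

\begin{proof}
By stationary phase, the kernel of $G\Pi$ has the form~\eqref{e:parametrix} with an amplitude $a$ supported where $\partial_xd(x,y)$ is as close to $V$ as we wish. The same holds for $G'\Pi$, with an amplitude $a'$ and the cone $V'$. Introduce polar coordinates $y=\exp_{x_0}(r\omega)$ and $y'=\exp_{x_0}(r'\omega')$. By Minkowski's inequality in $r,r'$, it is enough to bound on $L^2$, uniformly in $r,r',z$, the operator
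$$
F\mapsto h^{-1}\iint e^{i\Psi/h}a(x,y)\,a'(x+z,y')F(\omega,\omega')\,d\omega d\omega',\qquad \Psi:=d(x,y)+d(x+z,y').
$$
The first column of the matrix $\partial_x\partial_{(\omega,\omega')}\Psi$ is tangent to the ellipse $S_x^*M$ at the point $\partial_xd(x,y)$. It is nonzero for $x=x_0$, hence for $|x|<\delta_0$ if $\delta_0$ is small. The second column has the analogous description. Tangent lines to a centered ellipse are parallel only at equal or opposite points. So for small $\delta_0$ the matrix is nondegenerate on the support of the amplitude. The $L^2$ bound for nondegenerate oscillatory integrals~\cite[Theorem~2.1.1]{SoggeBook} finishes the proof.
\end{proof}

\section{Curvature of level sets}\label{s:level}

In this section, we bound the oscillation of the function $P$ from~\eqref{e:P} by the number of components of the sets $\{|u|>s\}$. The metric is arbitrary, and $K$ denotes its Gauss curvature.

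\begin{prop}\label{p:level}
Let $D$ be either $M$ or a closed disc in $M$ with smooth boundary. Then for each real-valued solution of~\eqref{e:eig} with $\lambda>0$ and each $A>0$,
$$
\int_D\frac{|\nabla P|^2}{(1+P/A)^3}\leq CA^2\big(\NN(u;D^\circ)+1\big)+\frac{CA}{h}\int_{\partial D}\big(P+h^4|\nabla^2u|^2\big).
$$
Here $C$ depends only on $\int_M|K|$ and on the total absolute geodesic curvature of $\partial D$.
\end{prop}

\begin{proof}
1. Let $H$ be the Hessian of $u$, viewed as an endomorphism of $TM$. Put $q:=h^2|\nabla u|^2$ and
$$
Y:=H\nabla u-(\Delta u)\nabla u,\qquad X:=\frac{Y}{|\nabla u|^2}\quad\text{on }\{\nabla u\neq0\}.
$$
Bochner's formula gives $\Div Y=K|\nabla u|^2-2\det H$. The Cayley--Hamilton theorem gives $Y\cdot\nabla|\nabla u|^2=-2(\det H)|\nabla u|^2$. Since $u=-h^2\Delta u$, we also have $\nabla P=2h^2Y$. Therefore
\begin{equation}\label{e:X}
\Div X=K,\qquad \nabla P\cdot X=\frac{|\nabla P|^2}{2q}\geq\frac{|\nabla P|^2}{2P}.
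\end{equation}
At a point where $u\neq0$ and $\nabla u\neq0$, let $\tau$ be a unit tangent to the level curve of $u$. Let $\kappa$ be the geodesic curvature of this curve with respect to the normal along which $|u|$ increases. Differentiating $u$ twice along the curve, we get
\begin{equation}\label{e:kappa}
u\,\nabla u\cdot X=-u\,\langle H\tau,\tau\rangle=|u|\,\kappa\,|\nabla u|.
\end{equation}

2. Define $\Phi$ by $\Phi(0)=0$ and $\Phi'(t)=t(1+t/A)^{-3}$. Then $0\leq\Phi'\leq A$ and $\Phi(\infty)=A^2/2$. The vector field
$$
Z:=\big(\Phi(P)-\Phi(u^2)\big)X=h^2\Big(\int_0^1\Phi'(u^2+\theta q)\,d\theta\Big)Y
$$
extends smoothly to $M$ and satisfies $|Z|\leq CAh^{-1}(P+h^4|H|^2)$. It vanishes on the critical set of $u$, so $\Div Z=0$ almost everywhere on that set. Also $\nabla P=0$ there. Off the critical set,
$$
\Div Z=\Phi'(P)\,\nabla P\cdot X-2\Phi'(u^2)\,u\,\nabla u\cdot X+K\big(\Phi(P)-\Phi(u^2)\big).
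$$
We integrate over $D$ and use~\eqref{e:X}, \eqref{e:kappa}, and the coarea formula:
\begin{equation}\label{e:integrated}
\frac12\int_D\frac{|\nabla P|^2}{(1+P/A)^3}\leq\int_0^\infty2s\,\Phi'(s^2)\Big(\int_{D\cap\{|u|=s\}}\kappa\Big)ds+\int_{\partial D}|Z|+CA^2.
\end{equation}

3. By Sard's theorem, almost every $s>0$ is a regular value of both $|u|$ and its restriction to $\partial D$. For such $s$, the set $U_s:=D\cap\{|u|\geq s\}$ is a compact surface with corners, and its exterior angles are positive. The number of corners is $n(s):=\#(\partial D\cap\{|u|=s\})$.

Since $u$ vanishes somewhere on $M$, each component of $U_s$ has nonempty boundary, and thus Euler characteristic at most $1$. At most $n(s)+1$ components meet $\partial D$, and at most $\NN(u;D^\circ)$ do not. The Gauss--Bonnet formula gives
$$
\int_{D\cap\{|u|=s\}}\kappa\leq2\pi\big(\NN(u;D^\circ)+n(s)\big)+C.
$$
Finally, $\int_0^\infty2s\,\Phi'(s^2)\,ds=A^2/2$, and by the coarea formula on $\partial D$,
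$$
\int_0^\infty2s\,\Phi'(s^2)\,n(s)\,ds\leq2A\int_{\partial D}|u|\,|\nabla u|\leq\frac Ah\int_{\partial D}P.
$$
Substituting these bounds into~\eqref{e:integrated} proves the proposition.
\end{proof}

\section{Additive energy near a crossing point}\label{s:energy}

In this section, we prove Theorem~\ref{t:reduction}. Let $u=u_j$ be real-valued solutions of~\eqref{e:eig} with semiclassical measure $\mu$. Let $x_0\in\Omega$ be a crossing point, and take linearly independent $\xi^1,\xi^2\in\supp\mu\cap S^*_{x_0}M$. We drop the index $j$, and all constants are independent of it. The absence of conjugate points is needed only in~\S\ref{s:large}.

\subsection{Two transversal waves}

Choose coordinates centered at $x_0$ in which the geodesic with initial covector $\xi^i$ has initial velocity $\partial_{x_i}$. Then $\det(\xi^1,\xi^2)>0$. Take closed conic neighborhoods $V_i$ of $\xi^i$ such that
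\begin{equation}\label{e:orientation}
\det(\xi,\xi')>0\quad\text{for all }\xi\in V_1,\ \xi'\in V_2.
\end{equation}
Take also closed cones $V_1',V_2'$ whose interiors cover $\RR^2\setminus\{0\}$ and which satisfy $V_i'\cap(\pm V_i)=\emptyset$. Let $\delta>0$ be small. In particular, we require that $\{|x|\leq10\delta\}\subset\Omega$ and that Lemma~\ref{l:bilinear} holds with $\delta_0=10\delta$ for the pairs $(V_1,V_2)$, $(V_1,V_1')$, and $(V_2,V_2')$.

Let $\vartheta\in C_0^\infty((-4\delta,4\delta);[0,1])$ equal $1$ on $[-3\delta,3\delta]$. Let $a_i\geq0$ be a symbol which is positive at $(x_0,\xi^i)$ and supported very close to this point. Define
$$
B_i:=\int\vartheta(t)\,e^{-ith\Delta/2}\Op_h(a_i)\,e^{ith\Delta/2}\,dt,\qquad f_i:=B_iu.
$$
By Egorov's theorem, $B_i\in\Psi_h^{\mathrm{comp}}$. Its principal symbol $\beta_i$ is nonnegative and is positive at $(x_0,\xi^i)$. If $\delta$ and then $\supp a_i$ are small enough, then
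\begin{equation}\label{e:WF}
\WF_h(B_i)\subset\{|x|<5\delta,\ |x_{3-i}|<\delta/2,\ \xi\in V_i,\ \dot x_i>0\},
\end{equation}
where $\dot x_i=\sum_lg^{il}\xi_l$. Changing $B_i$ by $\OO(h^\infty)$, we may assume that its kernel is supported in $\{|x|,|y|<6\delta\}$.

The commutator $[h\Delta,B_i]$ is a constant multiple of the same integral with $\vartheta'$ in place of $\vartheta$. Its wavefront set therefore lies outside $\{|x|\leq2\delta\}$, so that
\begin{equation}\label{e:local-solution}
(h^2\Delta+1)f_i=\OO(h^\infty)\quad\text{in }C^\infty(\{|x|\leq2\delta\}).
\end{equation}

Fix $\phi\in C_0^\infty(\{|x|<2\delta\};[0,1])$ equal to $1$ on the square $Q:=[-\delta,\delta]^2$. For $E\subset\RR^2$, define the \emph{additive energy on $E$} by
$$
\EE(E):=\int_E\phi^2|f_1f_2|^2\,dx.
$$
To measure the local size of $u$, fix $\chi\in C_0^\infty(\{|x|<8\delta\};[0,1])$ equal to $1$ on $\{|x|\leq7\delta\}$ and put
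$$
v:=\chi u,\qquad u^*:=k_h*v^2.
$$

\subsection{The lower bound}

The following argument is a stationary version of the bilinear virial identities for conserved currents, see~\cite{PV}.

\begin{lemm}\label{l:lower}
We have $\liminf_{j\to\infty}\EE(\RR^2)>0$.
\end{lemm}

\begin{proof}
Define vector fields $J_1,J_2$ on $Q$ by
$$
J_i^k:=\sqrt{\det g}\ \sum_lg^{kl}\operatorname{Re}\big(\bar f_i\,hD_lf_i\big).
$$
By~\eqref{e:local-solution}, their Euclidean divergences are $\OO(h^\infty)$. By~\eqref{e:WF}, $J_1=\OO(h^\infty)$ on the horizontal sides of $Q$ and $J_2=\OO(h^\infty)$ on its vertical sides. Hence the fluxes
$$
m_1:=\int_{-\delta}^\delta J_1^1(x_1,s)\,ds,\qquad m_2:=\int_{-\delta}^\delta J_2^2(s,x_2)\,ds
$$
are independent of $x_1$ and $x_2$ up to $\OO(h^\infty)$.

Take $\zeta\in C_0^\infty((-\delta,\delta))$ with $\zeta\geq0$, $\zeta(0)>0$, and $\int\zeta=1$. Averaging the flux against $\zeta$ and using the definition of $\mu$, we find
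$$
m_i\to\int\zeta(x_i)\,\dot x_i\,\beta_i^2\,d\mu.
$$
The integrand is nonnegative, and it is positive at $(x_0,\xi^i)\in\supp\mu$. So both limits are positive.

Put $\psi(x):=\int_{-\delta}^{x_2}J_1^1(x_1,s)\,ds$. Up to $\OO(h^\infty)$, we have $\nabla\psi=(-J_1^2,J_1^1)$, while $\psi=0$ on the bottom side of $Q$ and $\psi=m_1$ on the top side. The divergence theorem gives
$$
\int_Q\det(J_1,J_2)\,dx=\int_Q\nabla\psi\cdot J_2\,dx+\OO(h^\infty)=m_1m_2+\OO(h^\infty).
$$
By the Cauchy--Schwarz inequality, the left-hand side is at most
$$
C\|f_1f_2\|_{L^2(Q)}\ \big\|\,|h\nabla f_1|\,|h\nabla f_2|\,\big\|_{L^2(Q)}.
$$
The last factor is bounded by Lemma~\ref{l:bilinear} applied to $hD_kB_1$ and $hD_lB_2$, since $\Pi u=u$. Thus $\|f_1f_2\|_{L^2(Q)}$ is bounded below.
\end{proof}

\subsection{Small values}

We next estimate the energy on the set where $u^*$ is not too large.

\begin{lemm}\label{l:small}
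There exists $C$ such that for all $A>0$,
$$
\EE(\{u^*\leq A\})\leq Ch^2A^2\big(\NN(u;\Omega)+1\big)+ChA+Ch.
$$
\end{lemm}

\begin{proof}
1. For $c\in C_0^\infty(\RR^6)$ whose support in $x$ lies in $\supp\phi$, define
$$
T_c(w,w')(x):=(2\pi h)^{-4}\int e^{\frac ih((x-y)\cdot\xi+(x-y')\cdot\xi')}c(x,\xi,\xi')\,w(y)\,w'(y')\,dy\,dy'd\xi\,d\xi'.
$$
Its kernel is $\OO(h^{-4}\langle(x-y)/h\rangle^{-N}\langle(x-y')/h\rangle^{-N})$ for each $N$. Therefore $\|T_c(w,w')\|_{L^2}\leq C\|w\|_{L^4}\|w'\|_{L^4}$. Note also that $\|v\|_{L^4}^2\leq Ch^{-1/2}$ by~\eqref{e:sogge}. We claim that
\begin{equation}\label{e:vanishing}
c=0\ \text{ on }\{|\xi|_{g(x)}=|\xi'|_{g(x)}=1\}\quad\Longrightarrow\quad T_c(v,v)=\OO(h^{1/2})_{L^2}.
\end{equation}
Indeed, such a symbol can be written as $c'\cdot(|\xi|_{g(x)}^2-1)+c''\cdot(|\xi'|_{g(x)}^2-1)$, and by symmetry we consider only the first term. Integrate by parts in $y$ and replace $g(y)$ by $g(x)$. The latter costs a factor $\OO(|x-y|)$ in the kernel, so
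$$
T_{c'}\big((-h^2\Delta-1)v,v\big)=T_{c'\cdot(|\xi|_{g(x)}^2-1)}(v,v)+\OO\big(h\|v\|_{L^4}^2\big)_{L^2}.
$$
The left-hand side is $\OO(h^\infty)$, because $(h^2\Delta+1)v=0$ near $\supp\phi$. This proves~\eqref{e:vanishing}.

2. If $0<|\eta|_{g(x)}<2$, then $\eta=\xi+\xi'$ for a unique pair of unit covectors at $x$ with $\det(\xi,\xi')>0$. This pair depends smoothly on $(x,\eta)$. Put
$$
b(x,\eta):=\tfrac12\phi(x)\,\beta_1(x,\xi)\,\beta_2(x,\xi').
$$
By~\eqref{e:orientation} and~\eqref{e:WF}, $b$ is smooth and compactly supported in $\{0<|\eta|_g<2\}$. Moreover, for \emph{all} unit covectors $\xi,\xi'$ at $x$,
$$
b(x,\xi+\xi')=\tfrac12\phi(x)\big(\beta_1(x,\xi)\beta_2(x,\xi')+\beta_1(x,\xi')\beta_2(x,\xi)\big).
$$
Up to $\OO(h^\infty)$, the function $\Op_h(b)(v^2)$ equals $T_c(v,v)$, where $c$ is $b(x,\xi+\xi')$ cut off to a large ball in $(\xi,\xi')$. Up to $\OO(h^{1/2})_{L^2}$, the function $\phi f_1f_2$ equals $T_c(v,v)$ with $c$ given by the right-hand side above. Hence~\eqref{e:vanishing} yields
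$$
\phi f_1f_2=\Op_h(b)(v^2)+\OO(h^{1/2})_{L^2}.
$$
Next, \eqref{e:eig} implies that $P=(2+\frac12h^2\Delta)u^2$. The symbol $2-\frac12|\eta|_g^2$ does not vanish on $\supp b$, and neither does $\eta$. Put
$$
\widetilde P:=\big(2+\tfrac12h^2\Delta\big)v^2,\qquad b_k:=\frac{b\,\eta_k}{(\eta_1^2+\eta_2^2)(2-\frac12|\eta|_g^2)}.
$$
The composition formula and the bound $\|v^2\|_{L^2}\leq Ch^{-1/2}$ give
\begin{equation}\label{e:recover}
\phi f_1f_2=F+\OO(h^{1/2})_{L^2},\qquad F:=\sum_{k=1}^2\Op_h(b_k)\,hD_k\widetilde P.
\end{equation}

3. The function $F$ is supported in $\supp\phi$, and $\widetilde P=P$ on $\{|x|\leq2\delta\}$. By~\eqref{e:kernel} and the Cauchy--Schwarz inequality,
$$
|F(x)|^2\leq C\int_{|y|\leq2\delta}h^{-2}\langle(x-y)/h\rangle^{-16}\,|h\nabla P(y)|^2\,dy+\OO(h^\infty).
$$
For $|y|\leq 2\delta$, the first bound in~\eqref{e:elliptic} gives $P(y)\leq C\langle(x-y)/h\rangle^4u^*(x)$. Thus if $u^*(x)\leq A$, then $\langle(x-y)/h\rangle^{-12}\leq C(1+P(y)/A)^{-3}$. Integrating in $x$ and using~\eqref{e:recover}, we get
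$$
\EE(\{u^*\leq A\})\leq Ch^2\int_{|y|\leq2\delta}\frac{|\nabla P|^2}{(1+P/A)^3}\,dy+Ch.
$$
By the second bound in~\eqref{e:elliptic}, there exists $r\in[2\delta,3\delta]$ such that the integral of $P+h^4|\nabla^2u|^2$ over $\{|x|=r\}$ is at most $C$. Proposition~\ref{p:level} with $D=\{|x|\leq r\}$ finishes the proof.
\end{proof}

\subsection{Large values}\label{s:large}

The last estimate is a weighted form of the Hal\'asz--Montgomery large values method~\cite{Montgomery}, which was applied to eigenfunctions in~\cite{SoggeCritical}.

\begin{lemm}\label{l:large}
Assume that $M$ has no conjugate points. Then for each $\varepsilon>0$ there exists $L$ such that $\EE(\{u^*>Lh^{-1/2}\})\leq\varepsilon$ for all small $h$.
\end{lemm}

\begin{proof}
1. Put $A:=Lh^{-1/2}$ with $L\geq1$. By a microlocal partition of unity,
$$
v=G_1u+G_2u+\OO(h^\infty),
$$
where the operators $G_i\in\Psi_h^{\mathrm{comp}}$ are supported in $\{|x|,|y|<10\delta\}$ and $\WF_h(G_i)\subset\{\xi\in V_i'\}$. For small $h$ we then have
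$$
\{u^*>A\}\subset E_1\cup E_2,\qquad E_i:=\{k_h*|G_iu|^2>A/7\}.
$$
By symmetry it suffices to estimate $\EE(E_1)$. Write
$$
\EE(E_1)=\int W|f_2|^2\,dx,\qquad W:=\mathbf 1_{E_1}\phi^2|f_1|^2.
$$
Lemma~\ref{l:bilinear} for the pair $(V_1,V_1')$ shows that $W$ has small integral:
\begin{equation}\label{e:W1}
\int W\,dx\leq\frac7A\iint k_h(z)\,|f_1(x)|^2\,|G_1u(x-z)|^2\,dx\,dz\leq\frac CA.
\end{equation}
Let $R:=W^{1/2}B_2\Pi$, so that $\EE(E_1)\leq C\|Ru\|_{L^2(M)}^2$. Lemma~\ref{l:bilinear} for the pair $(V_1,V_2)$ gives
\begin{equation}\label{e:W2}
\|R\|_{L^2\to L^2}\leq C.
\end{equation}
The constants in~\eqref{e:W1} and~\eqref{e:W2} do not depend on $L$.

2. Fix a Schwartz function $\rho\geq0$ with $\rho(0)=1$ and $\hat\rho\in C_0^\infty$. For $S\geq1$, put $m(\tau):=\rho(S\tau)$. Then $m_\lambda\geq0$ and $m_\lambda u=u$, so
$$
\|Ru\|_{L^2}^2\leq\|R\,m_\lambda R^*\|_{L^2\to L^2}.
$$
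Fix $\vartheta_0\in C_0^\infty(\RR)$ equal to $1$ on $[-2r_0,2r_0]$, and write $m=m^0+m^1$ with $\hat m^0=\vartheta_0\hat m$. Since $\hat m(t)=S^{-1}\hat\rho(t/S)$, we have $\sup|m^0|\leq C/S$. By~\eqref{e:W2},
$$
\|R\,m^0_\lambda R^*\|_{L^2\to L^2}\leq C/S.
$$

The Fourier transform of $|\sigma|^2$ is supported in $[-r_0,r_0]$. Hence that of $|\sigma|^2m^1$ is compactly supported in $\{|t|\geq r_0\}$. By Lemma~\ref{l:dispersive} and~\eqref{e:kernel}, the kernel of $B_2\Pi\,m^1_\lambda\Pi^*B_2^*$ is bounded by $C_Sh^{-1/2}$. Estimating the operator norm by the Hilbert--Schmidt norm and using~\eqref{e:W1}, we obtain
$$
\|R\,m^1_\lambda R^*\|_{L^2\to L^2}\leq C_Sh^{-1/2}\int W\,dx\leq C_S/L.
$$
Altogether $\EE(E_1)\leq C/S+C_S/L$. We choose $S$ large, and then $L$ large depending on $S$.
\end{proof}

The three lemmas combine as follows.

\begin{proof}[Proof of Theorem~\ref{t:reduction}]
By Lemma~\ref{l:lower}, there exists $c_0>0$ such that $\EE(\RR^2)\geq2c_0$ for large $j$. Take $L$ from Lemma~\ref{l:large} with $\varepsilon=c_0$. Lemma~\ref{l:small} with $A=Lh^{-1/2}$ then gives
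$$
c_0\leq\EE(\{u^*\leq Lh^{-1/2}\})\leq CL^2h\,\NN(u;\Omega)+o(1).
$$
Thus $h\,\NN(u;\Omega)$ is bounded below for large $j$.
\end{proof}

\section{Surfaces of negative Euler characteristic}\label{s:genus}

In this section, we prove Theorem~\ref{t:genus}. The metric is now arbitrary. Assume that $u=u_j$ is a sequence of real-valued solutions of~\eqref{e:eig} with $h\to0$ and
\begin{equation}\label{e:bounded}
\NN(u;M)\leq N_0.
\end{equation}
After passing to a subsequence, it has a semiclassical measure $\mu$. We show that the geodesics in $\supp\mu$ foliate $M$ away from finitely many points.

\begin{lemm}\label{l:finite}
The measure $\mu$ has at most $N_0$ crossing points.
\end{lemm}

\begin{proof}
Let $\Omega$ be a neighborhood of a crossing point. Apply Lemmas~\ref{l:lower} and~\ref{l:small} with $A=\sup u^*\leq C\sup_\Omega u^2$. Together with~\eqref{e:bounded} they give $c\leq C(hA)^2+ChA$ for some $c>0$ and all large $j$. Therefore
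$$
\liminf_{j\to\infty}\ h\sup_\Omega u^2>0.
$$
Suppose that there are $N_0+1$ crossing points, and take neighborhoods of them with disjoint closures. For some $\varepsilon>0$ and all large $j$, each neighborhood meets the set $\{|u|>s\}$, where $s:=\varepsilon h^{-1/2}$.

By~\eqref{e:sogge} and~\eqref{e:elliptic}, $|\nabla u|\leq Ch^{-3/2}$. So $|u|>s/2$ on the ball of radius $c_\varepsilon h$ around any point of $\{|u|>s\}$. A component of $\{|u|>s\}$ of diameter $\ell$ contains the centers of at least $c\ell/h$ disjoint such balls. Hence
$$
c'_\varepsilon\,\ell h^{-2}\leq\|u\|_{L^6}^6\leq Ch^{-1},
$$
that is, $\ell=\OO(h)$. For large $j$, no component meets two of the neighborhoods. This gives $N_0+1$ components and contradicts~\eqref{e:bounded}.
\end{proof}

\begin{lemm}\label{l:onto}
The projection of $\supp\mu$ to $M$ is all of $M$.
\end{lemm}

\begin{proof}
Proposition~\ref{p:level} with $D=M$, together with~\eqref{e:bounded}, gives
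\begin{equation}\label{e:dirichlet}
\int_{\{P\leq2t\}}|\nabla P|^2\leq Ct^2\quad\text{for all }t>0.
\end{equation}
Suppose that the lemma is false. Then $u\to0$ in $L^2$ on some open set, and by~\eqref{e:elliptic}, $P\to0$ in $L^1(\Omega)$ for a smaller nonempty open set $\Omega$. Fix $t:=1/(4\Area(M))$.

We first show that $\Area(\{P>t\})\to0$. For $0<\varepsilon<t/2$, put
$$
w:=\min\Big(1,\ \frac{\max(0,\log(P/\varepsilon))}{\log(t/\varepsilon)}\Big).
$$
Summing~\eqref{e:dirichlet} over dyadic levels gives $\int_M|\nabla w|^2\leq C/\log(t/\varepsilon)$. For large $j$, the function $w$ vanishes on at least half of the area of $\Omega$. By the Poincar\'e inequality,
$$
\Area(\{P>t\})\leq\int_Mw^2\leq C/\log(t/\varepsilon),
$$
where $C$ does not depend on $\varepsilon$. Since $\varepsilon$ is arbitrary, the area tends to zero.

By~\eqref{e:dirichlet} and the Cauchy--Schwarz inequality, we now have $\int_{\{t<P<2t\}}|\nabla P|\to0$. The coarea formula gives regular values $t_j\in(t,2t)$ of $P$ such that the total length of $\{P=t_j\}$ tends to zero. This level set is a finite union of disjoint simple closed curves. A curve of length $\ell_i$ bounds a disc contained in a ball of radius $\ell_i$.

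These discs are nested or disjoint, so the complement of their union is connected. The function $P-t_j$ does not vanish on this complement, whose area tends to $\Area(M)$. Hence $P<t_j$ there for large $j$. By the last bound in~\eqref{e:sogge},
$$
1=\int_Mu^2\leq2t\Area(M)+C\sum_i\ell_i=\frac12+o(1),
$$
which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:genus}]
If the theorem fails, then some sequence satisfies~\eqref{e:bounded}. Let $x_1,\dots,x_k$ be the crossing points of its semiclassical measure $\mu$; there are finitely many by Lemma~\ref{l:finite}. For any other $x\in M$, Lemma~\ref{l:onto} shows that $\supp\mu\cap S_x^*M$ spans exactly one line. Since $\supp\mu$ is closed, this defines a continuous line field on $M\setminus\{x_1,\dots,x_k\}$.

We claim that the line field is radial near each $x_i$. Take two geodesics in $\supp\mu$ which cross transversally at $x_i$. Let $x\neq x_i$ be close to $x_i$, and let $\gamma$ be a geodesic in $\supp\mu$ through $x$. The direction of $\gamma$ makes an angle bounded below with at least one of the two geodesics. So $\gamma$ meets that geodesic transversally, at distance $\OO(d(x,x_i))$ from $x$ along $\gamma$. As $\supp\mu$ is invariant under the geodesic flow, the intersection is a crossing point. For $x$ close enough to $x_i$ it must be $x_i$, which proves the claim.

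Thus the line field has index $1$ at each $x_i$. The Poincar\'e--Hopf theorem for line fields~\cite{Hopf} gives $\chi(M)=k\geq0$, contrary to the assumption.
\end{proof}

\end{document}
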